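\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim*}{Claim}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Inf}{\mathrm{Inf}}
\newcommand{\tp}{\mathrm{top}}

\begin{document}
\title{The approximability threshold of acyclic job shop scheduling\\ is $\Theta(\log(\textrm{congestion}+\textrm{dilation}))$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\emph{Acyclic job shop scheduling} is store-and-forward packet routing in which traversals have arbitrary integer lengths and cannot be interrupted. Let $L$ be the maximum of congestion and dilation. For unit lengths, Leighton, Maggs and Rao showed that makespan $O(L)$ is always possible. For general lengths, Feige and Scheideler placed the worst case between $\Omega(L\log L/\log\log L)$ and $O(L\log L\log\log L)$. We prove that it is $\Theta(L\log L)$, and that the same holds for flow shops.

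We then show that no efficiently computable estimate is better than the trivial bound $L$ by more than a constant factor. Unless $\mathbf{NP}=\mathbf{RP}$, the optimum makespan cannot be approximated within $c\log L$, where $c>0$ is a universal constant. This determines the approximability of the optimum makespan up to a constant factor, both in terms of $L$ and in terms of the number of operations per job.
\end{abstract}

\section{Introduction}

A \emph{job shop} consists of machines and jobs. A job is a sequence of \emph{operations}, and each operation $o$ has a prescribed machine and a length $p(o)\ge0$. A schedule runs the operations of each job in order and without interruption, and a machine runs one operation at a time. An operation of length zero may be executed at any instant at which its machine is not in the middle of another operation. The goal is to minimize the \emph{makespan}, the time at which the last job ends.

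The instance is \emph{acyclic} if no job uses a machine twice. It is a \emph{flow shop} if every job uses every machine once, in a common order. Packet routing along given paths is the acyclic case with unit lengths, where the edges play the role of the machines.

The \emph{congestion} $C$ is the largest total length on one machine, and the \emph{dilation} $D$ is the largest total length of one job. Every schedule takes time at least $L:=\max\{C,D\}$. We write $\mu$ for the largest number of operations of positive length in a job, and $p_{\max},p_{\min}$ for the largest and the smallest positive length.

The theorem of Leighton, Maggs and Rao~\cite{LMR} says that $L$ is the optimum up to a constant factor when all lengths are equal. Rothvo\ss~\cite{Rot} gave a short proof of it, and showed that the optimum can exceed $C+D$ by a constant factor. For general integer lengths two questions arise. How far can the optimum be from $L$? And can an efficient algorithm locate the optimum more precisely than $L$ does? We answer both up to constant factors.

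\begin{theorem}\label{thm:upper}
Every acyclic job shop has a schedule of makespan $O(L\log(2\min\{\mu,p_{\max}/p_{\min}\}))$. For integer lengths this is $O(L\log (2L))$.
\end{theorem}

\begin{theorem}\label{thm:lower}
For arbitrarily large $L$, makespan $\Omega(L\log L)$ is necessary for
\begin{enumerate}
\item[a)] some flow shop with nonnegative integer lengths, and
\item[b)] some acyclic job shop with positive integer lengths.
\end{enumerate}
\end{theorem}

Our main result is the following.

\begin{theorem}\label{thm:hard}
There is a constant $c>0$ such that the following holds for every large enough integer $L_0$. Unless $\mathbf{NP}=\mathbf{RP}$, no polynomial time algorithm approximates the optimum makespan within a factor $c\log L_0$ on acyclic job shops with positive integer lengths and $C,D\le L_0$.
\end{theorem}

With integer lengths, both $\mu$ and $p_{\max}/p_{\min}$ are at most $L$. Hence Theorems~\ref{thm:lower} and~\ref{thm:hard} match Theorem~\ref{thm:upper} in each of the three parameters. They also apply to job shops that are not acyclic.

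The upper bound fixes the delays one level at a time, as in~\cite{LMR,Rot}. It replaces the Lov\'asz Local Lemma by the recently proved Koml\'os conjecture, which lets us balance operations of all lengths in the same step. The lower bounds start from an idea of Feige and Scheideler~\cite{FS}: a job that frequently passes through the machines of much longer operations cannot run at the same time as they do. The earlier constructions separate the lengths by polylogarithmic factors. We show that a factor of $2$ is enough.

Tight hardness meets another obstacle. One would like to reduce from graphs that are either $O(1)$-colorable or free of large independent sets. The 2-to-1 Games Theorem only gives graphs that are \emph{almost} $4$-colorable, while a schedule has to finish \emph{every} job. We get around this by letting each job visit a sequence of vertices. A job can then afford one badly colored vertex, and the jobs with two such vertices hardly interact.

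Two limitations should be stated. First, Theorem~\ref{thm:upper} estimates the optimum in linear time, but our construction of the schedule itself runs in polynomial time only when given an algorithm for Lemma~\ref{lem:komlos}. Second, we do not prove Theorem~\ref{thm:upper} for jobs that revisit machines.

\subsection{Related Work}

For general job shops with $m$ machines, Shmoys, Stein and Wein~\cite{SSW} and then Goldberg, Paterson, Srinivasan and Sweedyk~\cite{GPSS} obtained approximation factors that are, up to $\log\log$ terms, quadratic in $\log(m\mu)$. Feige and Scheideler~\cite{FS} proved the bounds $O(L\log L\log\log L)$ and $\Omega(L\log L/\log\log L)$ for acyclic instances. Mastrolilli and Svensson~\cite{MS} extended that lower bound to flow shops. Like ours, their flow shops contain operations of length zero.

The closest earlier hardness results are also in~\cite{MS}. By a reduction from graph coloring, they exclude every constant factor for acyclic job shops. They also exclude a factor $(\log L)^{1-\varepsilon}$ unless $\mathbf{NP}$ has randomized quasi-polynomial time algorithms. In the latter result $L$ grows with the instance, whereas Theorem~\ref{thm:hard} holds for each fixed large $L_0$. We borrow from~\cite{MS} the principle that adjacent vertices become jobs of different frequencies. Guruswami, Ren and Tang~\cite{GRT} recently proved polylogarithmic hardness for unit lengths when the chains of operations are replaced by arbitrary precedence constraints.

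\subsection{Organisation}

Section~\ref{sec:prelim} collects the results that we quote. Section~\ref{sec:upper} proves Theorem~\ref{thm:upper}. Section~\ref{sec:flow} treats flow shops and shows the blocking argument in its simplest form. Section~\ref{sec:lower} turns a graph into a job shop with positive lengths and completes the proof of Theorem~\ref{thm:lower}. Section~\ref{sec:hard} uses the same construction for Theorem~\ref{thm:hard}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary. A \emph{$w$-window} is an interval $[aw,(a+1)w)$ with $a\in\mathbb Z_{\ge0}$. Every time interval of length $2w$ contains a $w$-window. Given a schedule, we fix for each operation of length $p>0$ a $(p/2)$-window during which it runs, and call it the \emph{core} of the operation.

The upper bound needs the Koml\'os conjecture, which was proved by Guo, Fang and Lu.

\begin{lemma}[\cite{GFL}]\label{lem:komlos}
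There is a constant $K$ such that for every real matrix $M$ whose columns have Euclidean norm at most $1$, some vector $x$ with entries $\pm1$ satisfies $\|Mx\|_\infty\le K$.
\end{lemma}

The next two results are used only in Section~\ref{sec:color}. A \emph{2-to-1 game} is a distribution on triples $(y,z,\pi)$, where $y\in Y$, $z\in Z$ and $\pi:[2k]\to[k]$ is two-to-one. Its \emph{value} is the maximum of $\Pr[\pi(\ell(z))=\ell(y)]$ over labelings $\ell$ that map $Y$ to $[k]$ and $Z$ to $[2k]$.

\begin{lemma}[2-to-1 Games Theorem~\cite{DKKMS,KMS}]\label{lem:games}
For every $\gamma>0$ there is a $k$ such that it is $\mathbf{NP}$-hard to distinguish 2-to-1 games of value at least $1-\gamma$ from those of value at most $\gamma$.
\end{lemma}

We may assume that $z$ is uniform on $Z$. To achieve this, split each $z$ into a number of copies proportional to its degree. This does not change the value.

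For a $[0,1]$-valued function $h$ on a product space, $\Inf_i^{\le t}(h)$ is the usual degree-$t$ influence of coordinate $i$. It is convex in $h$, it is at most $1$, and its sum over $i$ is at most $t$. If the coordinates of $h$ are bundled into pairs, then the degree-$t$ influence of a pair is at most the sum of the degree-$2t$ influences of its two members~\cite{DMR}.

\begin{lemma}[Dinur, Mossel and Regev~\cite{DMR}]\label{lem:dmr}
There are a constant $a$ and a symmetric Markov operator $\mathcal T$ on $[4]^2$ with these properties.
\begin{enumerate}
\item[a)] It moves $(x_1,x_2)$ only to pairs $(x_1',x_2')$ with $\{x_1,x_2\}\cap\{x_1',x_2'\}=\emptyset$.
\item[b)] For every $\theta\in(0,1)$ there are $t,\xi>0$ such that, for all $k$, every $h:([4]^2)^k\to[0,1]$ with $\E[h]\ge\theta$ and $\max_i\Inf_i^{\le t}(h)<\xi$ satisfies $\langle h,\mathcal T^{\otimes k}h\rangle\ge\theta^a/2$.
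\end{enumerate}
\end{lemma}

In~\cite{DMR} the bound in b) is stated, up to an arbitrarily small error, as the probability that two $\rho$-correlated Gaussians fall into opposite tails of measure $\E[h]$. Here $\rho<1$ is the largest absolute value of a nontrivial eigenvalue of $\mathcal T$. By reverse hypercontractivity~\cite{MORSS} this probability is at least $\theta^{2/(1-\rho)}$.

\section{$O(\log\mu\cdot(\textrm{congestion}+\textrm{dilation}))$ scheduling}\label{sec:upper}

Set aside the operations of length zero and rescale time so that $L=\mu$. The \emph{size} $w(o)$ of an operation is the least power of two that is at least $\max\{p(o),1\}$. The sizes in one job sum to at most $4L$, and at most $2+\log\min\{\mu,p_{\max}/p_{\min}\}$ different sizes occur. Let $S$ be the least power of two with $S\ge L$. A \emph{scale} is a power of two in $[1,S]$.

We first find a tentative schedule in which each size, taken alone, causes constant load.

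\begin{lemma}\label{lem:balance}
There are times $0\le\tau(o)\le O(L)$ with the following properties.
\begin{enumerate}
\item[(A)] If $o'$ directly follows $o$ in a job, then $\tau(o')\ge\tau(o)+2w(o)$.
\item[(B)] For every machine, size $w$ and time $t$, the operations of size $w$ on that machine with $\tau(o)\in(t-w,t]$ have total length $O(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a job and a scale $s$. Scan the job and cut its operations of size at most $s$ into \emph{stretches} of consecutive operations. A stretch ends when the sum of $(w(o)/s)^{5/4}$ over its operations reaches $1$, when the next operation has size above $s$, or when the job ends. Every stretch satisfies
\begin{equation}\label{eq:stretch}
\sum_{o\text{ in the stretch}}(w(o)/s)^{5/4}\le2 .
\end{equation}
Lay the job out from time $0$, giving $2w(o)$ time units to each operation and leaving a gap of length $s$ after each stretch of scale $s$. Let $\tau_0(o)$ be the resulting start times. Counting the stretches by the reason they end, the gaps have total length at most
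\[
\sum_o\sum_{s\ge w(o)}s\Big(\frac{w(o)}s\Big)^{5/4}+\sum_o\sum_{s<w(o)}s+\sum_ss\ \le\ 8\sum_ow(o)+2S=O(L).
\]
We will choose a bit for each stretch. Let $b_s(o)$ be the bit of the scale-$s$ stretch containing $o$. For $s\ge w(o)$ define
\[
\tau_s(o):=\tau_0(o)+\sum_{s'\ge s}s'\,b_{s'}(o),
\]
where $s'$ ranges over scales, so that $\tau_{2S}=\tau_0$. Put $\tau(o):=\tau_{w(o)}(o)$. The delay of a stretch is absorbed by the gap that follows it. Hence (A) and $\tau(o)=O(L)$ hold for every choice of the bits.

Now fix a machine and a size $w$. For $s\ge w$ let
\[
F_s(t):=\frac1s\sum_{o:\ \tau_s(o)\in(t-s,\,t]}p(o),
\]
summing over the operations of size $w$ on this machine. This is the expected load at time $t$ if each of them is delayed by a further uniform amount from $[0,s)$. Initially $F_{2S}\le C/(2S)\le1$, and (B) asks for $F_w=O(1)$.

We choose the bits for $s=S,S/2,\dots,1$ in turn. Consider scale $s$. For each machine and each size $w\le s$, put $r:=s/w$, give the operations the weights $q(o):=p(o)/w\le1$, and sort them by $\tau_{2s}$. Cut this list into consecutive \emph{groups} of weight at most $2r^{4/5}$, such that all but the last have weight at least $r^{4/5}$.

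Form a matrix with one row for each group (over all machines and sizes) and one column for each stretch of scale $s$. Since the instance is acyclic, a group and a stretch share at most one operation $o$. The entry is $q(o)(w(o)/s)^{5/8}$ if they do, and $0$ otherwise. By~\eqref{eq:stretch} the columns have norm at most $\sqrt2$. Lemma~\ref{lem:komlos} therefore gives bits for which the signs $x(o):=2b_s(o)-1$ satisfy $|\sum q(o)x(o)|\le2Kr^{5/8}$ on every group.

A consecutive part of a list with weight $y$ contains at most $yr^{-4/5}+1$ whole groups and meets at most two more. Its signed sum thus has absolute value at most $2Kr^{5/8}(yr^{-4/5}+1)+4r^{4/5}$. By the definition of $F$,
\[
F_s(t)-F_{2s}(t)=\frac1{2r}\Big(\sum_{\tau_{2s}(o)\in(t-2s,\,t-s]}q(o)x(o)-\sum_{\tau_{2s}(o)\in(t-s,\,t]}q(o)x(o)\Big).
\]
Both sums run over consecutive parts of the list, and these have total weight $2rF_{2s}(t)$. It follows that
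\[
F_s(t)-F_{2s}(t)\le2Kr^{-7/40}F_{2s}(t)+2Kr^{-3/8}+4r^{-1/5},
\]
and so $1+F_s(t)\le\big(1+(2K+4)r^{-1/6}\big)\big(1+F_{2s}(t)\big)$. For fixed $w$, the ratio $r$ runs through distinct powers of two. The product of these factors is bounded by a constant, which proves (B).
\end{proof}

It remains to separate the sizes. This step is a variant of the frame expansion in~\cite{SSW,GPSS}.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Assign each operation $o$ to the first $w(o)$-window that starts no earlier than $\tau(o)$. By (A), the windows of a job are disjoint and appear in the right order. By (B), the operations assigned to one $w$-window can be run in a block of $O(w)$ time units, one after another on each machine. Run the nonempty blocks consecutively, ordered by the left endpoints of their windows. Each size contributes $O(L/w)$ blocks and hence $O(L)$ time.

No machine is in the middle of an operation at the boundary between two blocks. We can therefore execute each operation of length zero at the end of the block holding the previous positive operation of its job, or at time $0$ if there is none.
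\end{proof}

For equal lengths there is only one size, and we recover the $O(C+D)$ bound of~\cite{LMR}.

\section{An $\Omega(L\log L)$ lower bound for flow shops}\label{sec:flow}

Let $L=2^d$. An operation of length $2^f$, for $f\in[d]$, has \emph{class} $f$. We define flow shops $\mathcal F_j$ recursively, starting with the empty instance $\mathcal F_0$.

The machines of $\mathcal F_j$ form $L$ consecutive \emph{sections}. Section $k$ consists of new machines $M_{k,1},\dots,M_{k,d}$, followed by a copy of $\mathcal F_{j-1}$ with its own jobs. For each class $f$, divide the sections into runs of $2^{d-f}$ consecutive ones. For each run create $2^{d-f}$ \emph{new jobs}, each having an operation of length $2^f$ on $M_{k,f}$ for every section $k$ of the run. All other operations have length zero. There are $L$ new jobs of each class, and $C=D=L$.

Given a schedule, let $G(t)$ be the largest class of an operation whose core contains $t$, or $0$ if there is none.

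\begin{lemma}\label{lem:flow}
Let $T:=dL/8$. Every schedule for $\mathcal F_j$ with makespan at most $T$ satisfies $\int_0^TG(t)\,dt\ge jL/4$.
\end{lemma}

\begin{proof}
We use induction on $j$. Define $G_k\le G$ in the same way as $G$, but using only the copy of $\mathcal F_{j-1}$ in section $k$. The cores of the new jobs have total length $dL^2/2$. We split this time into two parts.

First consider the times $t$ at which $M_{k,f}$ runs a core and $G_k(t)<G(t)$. Over all $k$ and $f$ they contribute at most $d\sum_k\int(G-G_k)$.

Now fix a new job of class $f$, and consider the times at which it runs a core in a section $k$ with $G_k(t)=G(t)$. Call this common value $g$, and note that $g\ge f$. The set $\{t:G(t)=g\}$ is a union of $2^{g-1}$-windows, and the window $J$ containing $t$ contains the core of our job. Some machine of the copy in section $k$ is occupied by a single operation throughout $J$. Our job has to pass that machine before its next positive operation, and it cannot do so before $J$ ends. So the job has at most one such core in $J$, and this core has length $2^{f-g}|J|$.

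The job thus contributes at most $\int 2^{f-G(t)}\mathbf 1[G(t)\ge f]\,dt$. Summed over $f$, the integrand is at most $2$. Altogether,
\[
\frac{dL^2}2\le d\sum_{k=1}^L\int_0^T(G-G_k)+2LT .
\]
Hence $\int(G-G_k)\ge L/4$ for some $k$. The induction hypothesis gives $\int G_k\ge(j-1)L/4$.
\end{proof}

We always have $\int_0^TG\le dT=d^2L/8$. So $\mathcal F_{d^2}$ has no schedule of makespan $\frac18L\log L$, which proves Theorem~\ref{thm:lower}.a).

\section{An $\Omega(L\log L)$ lower bound with positive lengths}\label{sec:lower}

In this section and the next, a \emph{graph} on a set $V$ of $n$ vertices is a symmetric, doubly stochastic matrix $A$. Loops are allowed. The \emph{weight} of a set $E\subseteq V\times V$ is $\frac1n\sum_{(v,v')\in E}A(v,v')$. The graph is \emph{$(\varepsilon,\delta)$-dense} if $U\times U$ has weight at least $\delta$ whenever $|U|\ge\varepsilon n$. For Theorem~\ref{thm:lower}.b) it suffices to think of a single vertex with a loop.

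\subsection{The instance}\label{sec:instance}

Let $d$ be a large multiple of $4$, and let $c_0\ge1$ be an absolute constant that will come from Lemma~\ref{lem:color}. Put
\begin{gather*}
\varepsilon:=\frac1{1000d^3},\qquad\delta:=\varepsilon^{c_0},\qquad\beta:=2^{-2d},\qquad W:=\Big\lceil\frac3{\delta\beta^2}\Big\rceil,\qquad Q:=\frac{200\,d\,2^dW^2}\beta,\\
p_f:=2^fdWQ\quad(f\in[d]),\qquad P:=16p_d .
\end{gather*}
Note that $P=2^{O(d)}$. Let $N_0$ be large enough in terms of $d$.

For each \emph{class} $f\in[d]$ and each word $(v_1,\dots,v_d)\in V^d$ we create $N_0$ jobs. Each class thus has $N:=N_0n^d$ jobs. A job consists of $d$ consecutive \emph{phases}, and the $i$th phase has the \emph{letter} $v_i$. A phase of class $f$ contains $P/p_f$ \emph{long operations} of length $p_f$, which inherit its class and letter. Every long operation gets a machine of its own.

Let $m_f=dN2^{d-f+4}$ be the number of long operations of class $f$. Every letter occurs on exactly $m_f/n$ of them. Their total number is $m:=\sum_fm_f\le d2^{d+4}N$.

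The jobs interact through \emph{probes}, which are operations of length $1$. Directly after each long operation of class $f$ and letter $v$ we insert $W$ probes for every class $g>f$. They belong to the same phase, and their machines are drawn independently as follows. Choose a letter $v'$ with probability $A(v,v')$. Then choose a uniformly random long operation of class $g$ and letter $v'$, and use its machine.

Finally, we delete all probes on machines that received more than $Q$ probes, and all probes that share both job and machine with another probe. A long operation is \emph{damaged} if one of the probes inserted after it was deleted. The resulting instance is acyclic, and
\begin{equation}\label{eq:L}
C\le P,\qquad dP\le D\le2dP=2^{O(d)} .
\end{equation}

Let $X$ be a set of long operations of class $g$. A long operation of a lower class \emph{misses} $X$ if each of its $W$ probes for class $g$ had probability at least $\delta\beta$ of landing in $X$, but none of them did.

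\begin{lemma}\label{lem:draw}
With probability at least $0.98$, both of the following hold.
\begin{enumerate}
\item[a)] At most $\beta m$ long operations are damaged.
\item[b)] For every class $g$ and every set $X$ of long operations of class $g$, at most $\beta m$ long operations miss $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $A$ is doubly stochastic, a machine of class $g$ receives $W\sum_{f<g}m_f/m_g\le2^dW$ probes in expectation. By Markov's inequality, a given probe lands on a machine with more than $Q$ probes with probability at most $2^dW/Q$. A job has at most $d^22^{d+3}W$ probes, and each of them hits a given machine with probability at most $n/N\le1/N_0$. So a long operation is damaged with probability at most
\[
dW\Big(\frac{2^dW}Q+\frac{d^22^{d+3}W}{N_0}\Big)\le\frac\beta{100}.
\]
Hence a) fails with probability at most $0.01$.

For b), take a union bound over $g$, over $X$ and over the set of operations that miss $X$. The failure probability is at most $d\cdot2^m\cdot2^m\cdot e^{-\delta\beta W\cdot\beta m}\le d(4e^{-3})^m\le0.01$.
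\end{proof}

\subsection{Dense graphs force long schedules}

\begin{lemma}\label{lem:sound}
Suppose that the graph is $(\varepsilon,\delta)$-dense and that the conclusions of Lemma~\ref{lem:draw} hold. Then every schedule has makespan more than $T:=2^{-18}d^2P$.
\end{lemma}

\begin{proof}
Suppose that some schedule ends by time $T$. We will show that the classes essentially have to take turns on each letter. We then show that most words cannot be completed in the turns of their class. Only cores of long operations are considered.

Let $X_g(t)$ be the set of long operations of class $g$ whose core contains $t$. A letter $v$ is \emph{$g$-busy} at time $t$ if $X_g(t)$ contains at least a $\beta$-fraction of the long operations of class $g$ and letter $v$. Let $\tp(v,t)$ be the largest such $g$, or $0$ if there is none. For $g\ge1$, the set $\{t:\tp(v,t)=g\}$ is a union of $(p_g/2)$-windows. We call these the \emph{$g$-turns} of $v$. All turns of $v$ are pairwise disjoint.

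Let $o$ be a long operation of class $f$ and letter $v$ whose core contains $t$, and let $g=\tp(v,t)$. We say that $o$ is \emph{regular at $t$} if $g=f$, or if $g>f$ and $o$ is followed by an undeleted probe of its own on a machine of $X_g(t)$. Otherwise $o$ is \emph{irregular at $t$}.

\begin{claim*}
Summed over all long operations, the irregular core time is at most $d^2NP/100$.
\end{claim*}

Damaged operations contribute at most $\beta mP$. Now fix $t$, and define
\[
V_g:=\{v:\tp(v,t)=g\},\qquad U_g:=\Big\{v\in V_g:\sum_{v'\in V_g}A(v,v')<\delta\Big\}.
\]
The set $U_g\times U_g$ has weight less than $\delta$, so $|U_g|<\varepsilon n$. An undamaged operation of class $f$ and letter $v$ that is irregular at $t$ is of one of three kinds.
\begin{itemize}
\item We have $\tp(v,t)<f$. Then $v$ is not $f$-busy. There are at most $\beta m$ such operations.
\item We have $v\in U_g$ for some $g$. At most $dN\cdot d\cdot d\varepsilon=N/1000$ jobs contain such a letter, and each job runs only one operation at time $t$.
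\item We have $v\in V_g\setminus U_g$ for some $g>f$. Each probe for class $g$ then had probability at least $\delta\beta$ of landing in $X_g(t)$, so the operation misses $X_g(t)$. There are at most $d\beta m$ such operations.
\end{itemize}
For large $d$ we have $(d+1)\beta m\le N/1000$. The irregular core time is thus at most $TN/500+NP/1000$, and the claim follows.

\medskip
Next we bound the regular core time of a phase of class $f$ and letter $v$. Let $I$ be the interval from the start of its first long operation to the end of its last one. Define
\[
a_f(v,t):=2^{f-\tp(v,t)}\cdot\mathbf 1[\tp(v,t)\ge f],\qquad\text{so that}\qquad\sum_{f=1}^da_f(v,t)\le2 .
\]
A core that is regular at some time lies inside a $g$-turn $J$ of $v$ with $g\ge f$. The phase has at most one regular core in $J$. For $g=f$ this holds because the core is $J$ itself. For $g>f$, the core is followed by a probe on a machine that is occupied throughout $J$, so the next long operation starts after $J$ ends. The length of the core is $p_f/2=\int_Ja_f(v,t)\,dt$. At most two turns meet $I$ without being contained in it. The regular core time of the phase is therefore at most
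\[
\int_Ia_f(v,t)\,dt+p_f .
\]
A phase has core time $P/2$. Call it \emph{clean} if at most $P/8$ of this time is irregular. Since $p_f\le P/16$, every clean phase satisfies
\begin{equation}\label{eq:clean}
\int_Ia_f(v,t)\,dt\ge P/4 .
\end{equation}

Call a job clean if at least $d/2$ of its phases are clean. By the claim, at most $0.08\,d^2N$ phases are not clean, and so at most $0.16\,dN$ jobs are not clean. Hence all but at most $0.32\,d$ classes have at least $N/2$ clean jobs.

Let $\bar a_f(t)$ be the average of $a_f(v,t)$ over $v\in V$. As $\sum_f\int_0^T\bar a_f\le2T$, fewer than $d/2$ classes have $\int_0^T\bar a_f>4T/d$. We can thus fix a class $f$ that has at least $N/2$ clean jobs and satisfies $\int_0^T\bar a_f\le2^{-16}dP$.

Cut $[0,T]$ into $d/4$ consecutive \emph{periods}, on each of which $\bar a_f$ has integral at most $2^{-14}P$. A letter $v$ is \emph{fast} in a period if $a_f(v,\cdot)$ has integral at least $P/4$ over it. By Markov's inequality, at most a $2^{-12}$-fraction of the letters are fast in any given period.

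In a clean job, fewer than $d/4$ phases straddle a boundary between periods. By~\eqref{eq:clean}, a clean job of class $f$ therefore has $d/4$ phases that each lie in one period and whose letters are fast there. There are at most $2^d$ choices for the positions of these phases in the word. There are at most $2^{d/2}$ choices for the nondecreasing sequence of their periods. For each choice, at most a $(2^{-12})^{d/4}$-fraction of all words have fast letters in these positions. The fraction of clean jobs in class $f$ is thus at most $2^{3d/2}\cdot2^{-3d}<1/2$, a contradiction.
\end{proof}

The graph with one vertex is $(\varepsilon,\delta)$-dense. Lemmas~\ref{lem:draw} and~\ref{lem:sound} together with~\eqref{eq:L} give an instance with optimum at least $2^{-19}dL$ and $\log L=O(d)$. This proves Theorem~\ref{thm:lower}.b).

\section{An $\Omega(\log L)$ hardness of approximation}\label{sec:hard}

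A graph is \emph{$\eta$-almost $4$-colorable} if, for some map $\chi:V\to[4]$, the pairs $(v,v')$ with $\chi(v)=\chi(v')$ have weight at most $\eta$. We show that such graphs are hard to tell apart from dense ones, and that they yield short schedules.

\subsection{Almost colorable vs.\ dense graphs}\label{sec:color}

The next lemma is the reduction of~\cite{DMR} applied to Lemma~\ref{lem:games}. We include the proof because we need the density to be polynomial in $\varepsilon$ and independent of $\eta$.

\begin{lemma}\label{lem:color}
There is a constant $c_0$ such that for all $\varepsilon\in(0,\frac12)$ and $\eta>0$ it is $\mathbf{NP}$-hard to distinguish $\eta$-almost $4$-colorable graphs from $(\varepsilon,\varepsilon^{c_0})$-dense graphs.
\end{lemma}

\begin{proof}
Take $t,\xi$ from Lemma~\ref{lem:dmr} for $\theta=\varepsilon/2$. Take a game from Lemma~\ref{lem:games} with $\gamma<\min\{\eta/2,\ \varepsilon\xi^2/(64t)\}$, and let $V:=Z\times[4]^{2k}$. A two-to-one map $\pi$ identifies $x\in[4]^{2k}$ with a point $x^\pi\in([4]^2)^k$, whose $i$th entry lists the two coordinates in $\pi^{-1}(i)$.

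We draw a random pair of vertices as follows. Draw $y$, and then draw $(z,\pi)$ and $(z',\pi')$ independently conditioned on $y$. Draw $x$ uniformly, and obtain $x'$ by letting $(x')^{\pi'}$ be one step of $\mathcal T^{\otimes k}$ from $x^\pi$. The pair is $((z,x),(z',x'))$. This distribution is symmetric and has uniform marginals, so it is the weight function of a graph.

Suppose that a labeling $\ell$ has value at least $1-\gamma$. Give $(z,x)$ the color $x_{\ell(z)}$. If both constraints of a random pair are satisfied, then its two colors differ by Lemma~\ref{lem:dmr}.a). So the graph is $2\gamma$-almost $4$-colorable.

Now suppose that the value is at most $\gamma$, and let $|U|\ge\varepsilon n$. Let $h_z$ be the indicator function of $\{x:(z,x)\in U\}$, and define $h_z^\pi(x^\pi):=h_z(x)$ and $h_y:=\E[h_z^\pi\mid y]$. The weight of $U\times U$ equals $\E_y\langle h_y,\mathcal T^{\otimes k}h_y\rangle$. With probability at least $\varepsilon/2$ over $y$, the mean of $h_y$ is at least $\varepsilon/2$.

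Call $y$ \emph{influential} if $\Inf_i^{\le t}(h_y)\ge\xi$ for some $i$, and label it with such an $i$. Label each $z$ with a uniformly random element of $\{b:\Inf_b^{\le2t}(h_z)\ge\xi/4\}$, if this set is nonempty. The set has at most $8t/\xi$ elements. Choose all other labels arbitrarily.

Given an influential $y$ with label $i$, convexity shows that $\Inf_i^{\le t}(h_z^\pi)\ge\xi/2$ with probability at least $\xi/2$. In that event the set of $z$ meets $\pi^{-1}(i)$. The expected value of the labeling is thus at least $\Pr[y\text{ is influential}]\cdot\xi^2/(16t)$. By the choice of $\gamma$, we get $\Pr[y\text{ is influential}]<\varepsilon/4$.

Lemma~\ref{lem:dmr}.b) therefore applies to $h_y$ with probability at least $\varepsilon/4$. The weight of $U\times U$ is at least $\frac\varepsilon8(\frac\varepsilon2)^a\ge\varepsilon^{2a+4}$, and we take $c_0:=2a+4$.
\end{proof}

\subsection{Almost colorable graphs allow short schedules}

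We return to the instance of Section~\ref{sec:instance}, and put $H:=2^{d+3}W$ and $\eta:=(4d^3H)^{-2}$.

\begin{lemma}\label{lem:complete}
If the graph is $\eta$-almost $4$-colorable, then with probability at least $0.99$ the instance has a schedule of makespan at most $60dP$.
\end{lemma}

\begin{proof}
Fix the coloring $\chi$ before the probes are drawn. A letter $v$ is \emph{bad} if $\sum_{v':\chi(v')=\chi(v)}A(v,v')>\sqrt\eta$, and \emph{good} otherwise. At most a $\sqrt\eta$-fraction of the letters are bad. A job is \emph{bad} if at least two of its phases have bad letters, and \emph{good} otherwise.

Each probe \emph{links} its own phase to the phase whose machine it uses. Call a probe \emph{troublesome} if it links
\begin{enumerate}
\item[(i)] two phases whose letters are good and have the same color, or
\item[(ii)] phases of two bad jobs.
\end{enumerate}
Let $\Gamma$ be the simple graph on the jobs in which two jobs are adjacent if a troublesome probe was drawn between them.

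\begin{claim*}
With probability at least $0.99$, the graph $\Gamma$ is $3$-colorable.
\end{claim*}

Each class has $dN/n$ phases with any given letter, and a phase has at most $H$ probes for any given class. Consider two phases of different classes with letters $v$ and $v'$. As $A$ is symmetric, the expected number of probes linking them is at most $H\cdot A(v,v')\cdot n/(dN)$, whichever of the two has the lower class.

Fix a phase and sum this bound over all other phases. Probes of kind (i) contribute at most $dH\sqrt\eta$. For kind (ii), consider the phases with a given class and letter. At most a $d\sqrt\eta$-fraction of them belong to bad jobs, since one of the other letters of the job has to be bad. So these probes contribute at most $d^2H\sqrt\eta$.

Let $\lambda(j,j')$ be the expected number of troublesome probes between jobs $j$ and $j'$. We have shown that
\[
\sum_{j'}\lambda(j,j')\le2d^3H\sqrt\eta=\frac12\qquad\text{and}\qquad\lambda(j,j')\le\frac{dHn}N .
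\]
Different edges of $\Gamma$ need different probes, and the probes are independent. Hence any set of pairs appears in $\Gamma$ with probability at most the product of their $\lambda$-values.

A connected graph with more edges than vertices contains a path together with two further edges between vertices of the path. The expected number of such subgraphs in $\Gamma$ is at most
\[
\sum_{k\ge1}dN\cdot2^{1-k}\cdot k^4\Big(\frac{dHn}N\Big)^2=O\Big(\frac{d^3H^2}{N_0}\Big)\le0.01 .
\]
If there is none, then every component of $\Gamma$ has at most one cycle. The claim follows.

\medskip
Suppose that we start a set of phases together, and that no probe links two of them. Run them greedily. No long operation ever waits. A probe competes with fewer than $Q$ other probes, so it ends within $Q$ time units of becoming available. Each long operation is followed by at most $dW$ probes, and $dWQ\le p_f$. All the phases therefore end within a \emph{slot} of length $2P$.

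We schedule the three color classes of $\Gamma$ one after another. Inside one of them there is no troublesome probe. Its bad jobs are thus not linked at all, and they finish together in $d$ slots. Its good jobs are scheduled in three stages.
\begin{enumerate}
\item Run $d$ rounds of four slots, one for each color of $\chi$. In the slot of a color, every job whose next phase has a good letter of that color executes this phase. These phases are not linked, as a link would be of kind (i). Afterwards every job has either finished or reached its only phase with a bad letter.
\item Run $d$ slots, one for each class, in which the phases with bad letters are executed. Phases of the same class are never linked.
\item Repeat the first stage.
\end{enumerate}
In total we use $3\,(d+4d+d+4d)=30d$ slots.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $d$ be the largest multiple of $4$ with $2dP\le L_0$. By~\eqref{eq:L} we have $d=\Omega(\log L_0)$, and the instance satisfies $C,D\le L_0$. The numbers $d,\varepsilon,\eta,N_0$ depend only on $L_0$. So a graph from Lemma~\ref{lem:color} can be turned into the instance of Section~\ref{sec:instance} in randomized polynomial time.

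If the graph is $\eta$-almost $4$-colorable, then the optimum is at most $60dP$ with probability at least $0.99$. If it is $(\varepsilon,\delta)$-dense, then the optimum exceeds $2^{-18}d^2P$ with probability at least $0.98$. An approximation within a factor $2^{-18}d/60=\Omega(\log L_0)$ distinguishes these cases. It would give $\mathbf{NP}\subseteq\mathbf{BPP}$, and hence $\mathbf{NP}=\mathbf{RP}$.
\end{proof}

\end{document}
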